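# A sharp threshold for every level of sum-of-squares on random XOR

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\mathcal I$ be a random $k$-XOR instance with $n$ variables and about $cn^{k/2}$ equations, and consider its sum-of-squares relaxation of degree $D$. We determine the density at which this relaxation starts to certify that $\mathcal I$ is far from satisfiable, which was previously known only up to a constant factor. For every $k\ge3$ and every even $D\ge k$ there is a constant $c^\star_{k,D}$ such that the relaxed value tends to $1$ when $c<c^\star_{k,D}$ and stays bounded away from $1$ when $c>c^\star_{k,D}$. This constant is the reciprocal of the growth rate of the $k$-edge-connected $k$-regular multigraphs of carving width at most $D$. Finally, we compute it in closed form at the first level of the hierarchy for all even $k$. For instance, $c^\star_{4,4}=(5-2\sqrt6)/12$.

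## 1 Introduction

Refuting random constraint satisfaction problems is a basic task in average-case complexity. Its presumed difficulty underlies hardness results in approximation, learning and cryptography [9, 12]. The central example is $k$-XOR, because refutation algorithms for other predicates proceed by reduction to it [3]. Gaussian elimination decides whether all the equations can be satisfied. The real problem is therefore to certify that every assignment violates a *constant fraction* of them, and the benchmark method for this is the sum-of-squares (SoS) hierarchy.

A long line of work has placed the threshold for constant-degree SoS at order $n^{k/2}$ equations, most recently with no logarithmic loss [7, 17, 20]. These results leave an unspecified constant factor between success and failure. To our knowledge, it was open for every $k\ge3$ and every degree whether the transition is sharp, and where it lies. We answer both questions.

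Our **main contributions** are the following:

- We prove that every fixed level of SoS has a sharp threshold on random $k$-XOR, for both even and odd $k$.
- We identify the critical constant as the radius of convergence of an explicit graph-counting series.
- We evaluate this radius when $D=k$ is even. For $k=4$, refutation begins when the usual graph on pairs of variables has average degree only $5-2\sqrt6\approx0.101$.

**Related work —** Grigoriev [11] and Schoenebeck [18] constructed SoS solutions from bounded-width Gaussian elimination, and our lower bound uses their construction. Kothari, Mori, O'Donnell and Witmer [12] posed the goal of finding the best trade-off between density, degree and refutation strength, and attained it up to logarithmic factors. Upper bounds were given in [3, 14, 19], and their logarithmic factors were removed by d'Orsi and Trevisan [7] and by Schmidhuber and Hastings [17].

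Closest to us, Zhu, Ren and Liu [20] determine the required degree up to constant factors. Their lower bound also counts pairings of variable occurrences that admit recursive cuts. An exact threshold requires this count to lose nothing at the exponential scale, and it requires a refutation argument that works down to the same constant. Thresholds given by graph enumeration have appeared before in random topology [13].

## 2 Setting and motivation

Fix $k\ge3$, an even integer $D\ge k$, and $c>0$. Each $k$-subset $C\subset[n]$ belongs to $\mathcal I$ independently with probability
$$p=k!\,c\,n^{-k/2}.$$
It then imposes the constraint $\prod_{i\in C}x_i=\sigma_C$ on $x\in\{\pm1\}^n$, where $\sigma_C$ is an independent uniform sign. With high probability, $m=|\mathcal I|=(c+o(1))n^{k/2}$, and no assignment satisfies more than a fraction $1/2+o(1)$ of the constraints.

A *pseudo-expectation* of degree $D$ is a family of real numbers $\tilde{\mathbb E}x_A$, indexed by sets $A\subset[n]$ with $|A|\le D$. We require that $\tilde{\mathbb E}x_\emptyset=1$ and that the matrix $(\tilde{\mathbb E}x_{X\triangle Y})_{|X|,|Y|\le D/2}$ be positive semidefinite. The relaxed value is
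$$\mathrm{SoS}_D(\mathcal I)=\max_{\tilde{\mathbb E}}\ \frac1m\sum_{C\in\mathcal I}\frac{1+\sigma_C\,\tilde{\mathbb E}x_C}{2}.$$

**Diagrams —** Multiplying constraints cancels the variables they share. We record these cancellations by a graph with one vertex per constraint. Every vertex of a *graph* has $k$ slots. Some slots at distinct vertices are paired into edges, and the other slots are *legs*. For a vertex set $X$, let $\partial X$ be the number of slots of $X$ that are not paired with a slot of $X$.

**Definition.** A nonempty graph is a *diagram* if:

1. $\partial X\ge k$ for every nonempty vertex set $X$;
2. its vertex set can be split recursively in two, down to single vertices, so that every set which appears, including the whole set, has $\partial X\le D$.

Let $a_v$ be the number of diagrams on the vertex set $[v]$ with exactly $k$ legs, where the slots at each vertex and the legs are labelled. We define
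$$c^\star_{k,D}=\text{the radius of convergence of }\ \Gamma(z)=\sum_{v\ge1}a_v\frac{z^v}{v!}.$$
Joining the $k$ legs to one more vertex identifies these diagrams with the $k$-edge-connected $k$-regular multigraphs of carving width at most $D$, in the sense of [16].

## 3 Main results

### 3.1 The sharp threshold

**Theorem 1 (Sharp threshold).** *For every $k\ge3$ and every even $D\ge k$, we have $0<c^\star_{k,D}<\infty$, and the following hold.*

*(a) If $c<c^\star_{k,D}$, then with high probability $\mathrm{SoS}_D(\mathcal I)\ge1-n^{-1/2}(\log n)^{O(1)}$.*

*(b) If $c>c^\star_{k,D}$, there is $\varepsilon=\varepsilon(k,D,c)>0$ such that with high probability $\mathrm{SoS}_D(\mathcal I)\le1-\varepsilon$.*

**Proof sketch and remarks —** Complete proofs are in Appendix A.

1. The instance contains on the order of $(a_vc^v/v!)\,n^{k/2}$ copies of $k$-leg diagrams with $v$ vertices. By condition 2, each copy yields a new constraint that degree-$D$ SoS can derive. Above the threshold, a suitable fixed $v$ gives an arbitrarily large multiple of $n^{k/2}$ such constraints. We combine them with a small reserve of unused constraints and apply a non-backtracking spectral bound.
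2. Condition 1 appears because we measure the *fraction* of violated constraints. A configuration with fewer than $k$ legs occurs only $o(m)$ times, so SoS can afford to ignore it.
3. The main difficulty lies below the threshold. A derivation may reuse constraints, and may involve variables that occur more than twice, so it need not look like a diagram. We show that, after deleting $o(m)$ constraints, every derivable set splits into boundedly many pieces of diagrams. A first moment bound then excludes any contradiction.

### 3.2 The first level in closed form

**Theorem 2 (Explicit constant).** *Let $k=2r\ge4$ and $\kappa=\frac12\binom kr$. Then*
$$c^\star_{k,k}=\frac{r!}{k!}\left(\sqrt\kappa-\sqrt{\kappa-1}\right)^2 .$$
*In particular, $c^\star_{4,4}=(5-2\sqrt6)/12\approx0.00842$.*

The standard spectral method uses the graph in which two $r$-sets are adjacent when their union is a constraint. Its average degree tends to $\lambda=k!\,c/r!$. Theorem 2 places the SoS threshold at $\lambda\approx1/(4\kappa)$, far below average degree one.

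**Proof sketch —** When $D=k$, a diagram with at least two vertices is a chain along exactly one of the $\kappa$ ways of halving its legs. This gives a quadratic equation for $\Gamma$.

## 4 Conclusion

We have located the exact density at which each fixed level of SoS starts to refute random XOR. Our results do not cover the critical point itself, and they do not determine the relaxed value above it. Closed forms for the other pairs $(k,D)$, and sharp thresholds for predicates such as $k$-SAT, remain open.

## Appendix A. Proofs of Main Results

### A.1 Notation

We write $c^\star=c^\star_{k,D}$. The letter $L$ denotes constants that depend only on $k,D,c$, and may change from line to line.

In a graph, $\delta(X)$ is the number of edges leaving $X$, so it ignores legs. Both $\delta$ and $\partial$ are submodular, and $\delta$ is symmetric. When $k$ is even, $\partial X$ is always even. In an induced subgraph, edges to deleted vertices become legs.

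A *system* $W$ is a finite family of $k$-sets. The *degree* of a variable is its number of occurrences in $W$. We use the following notation:

- $V(W)$ is the set of variables that occur, and $\oplus W$ is the set of those with odd degree.
- $\mathrm{one}(W)$ is the number of variables of degree one, and $\mathrm{ex}(W)=\sum_x(\deg x-2)_+$.
- For $W\subset\mathcal I$, $\sigma_W=\prod_{C\in W}\sigma_C$.

We also set
$$b(W)=2|V(W)|-k|W|=\mathrm{one}(W)-\mathrm{ex}(W)\le|{\oplus}W|.$$

A system *carries* a graph if its members are the vertices, the slots at $C$ are the variables of $C$, and every edge joins two occurrences of one variable.

A *derivation* in $W$ is a sequence of subsets $T\subset W$ with $|{\oplus}T|\le D$. Each term has at most one element or is the symmetric difference of two earlier terms. The terms of derivations are called *derivable*.

### A.2 State of the art

A *carving* of a graph is a tree whose inner nodes have degree three and whose leaves are the vertices of the graph. Its *width* is the largest value of $\delta$ on a set cut off by a tree edge. We use the following result, specialized to $\delta$.

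**Theorem 3 ([10, Theorem 2.1]).** *A graph with a carving of width at most $D$ has one of width at most $D$ that is also linked, in the following sense. Let $e_i,\dots,e_j$ be a path in the tree, and let $P_l$ be the set of leaves on the initial side of $e_l$. Then*
$$\min_{P_i\subset X\subset P_j}\delta(X)=\min_{i\le l\le j}\delta(P_l).$$

The next lemma is in the spirit of the known relation between width parameters and Tseitin formulas [2]. Its proof uses the uncrossing method of [15].

**Lemma 4.** *Consider a sequence of vertex sets of a graph, all with $\delta\le D$. Suppose that each has at most one element or is the symmetric difference of two earlier ones. If the whole vertex set appears, the graph has a carving of width at most $D$.*

*Proof.* Call $Y$ *buildable* if $|Y|\le1$, or if $\delta(Y)\le D$ and $Y$ is a disjoint union of two smaller buildable sets. It suffices to show by induction that every term $T$ lies in a buildable set. So suppose that $T\subset Y_1\cup Y_2$, with $Y_1,Y_2$ buildable.

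Let $Y$ minimize $\delta$ subject to $T\subset Y\subset Y_1\cup Y_2$. Then $\delta(Y)\le D$. For $X\subset Y_1\cup Y_2$,
$$\delta(X\cap Y)\le\delta(X)+\delta(Y)-\delta(X\cup Y)\le\delta(X).$$
Hence $Y_1\cap Y$ and $Y_2\cap Y$ are buildable, and we may assume that $Y=Y_1\cup Y_2$.

Now let $Z$ minimize $\delta$ subject to $Y_1\setminus Y_2\subset Z\subset Y_1$. The same argument shows that $Z$ is buildable. For $X\subset Y_2$, symmetry and submodularity give
$$\delta(X\setminus Z)\le\delta(X)+\delta(Z)-\delta(Z\setminus X)\le\delta(X).$$
So $Y_2\setminus Z$ is buildable, and therefore so is $Y=Z\sqcup(Y_2\setminus Z)$. ∎

### A.3 Elementary properties of diagrams

A vertex set is *tight* if $\partial X=k$.

**Lemma 5.**

*(a) Gluing two diagrams along at most $k/2$ pairs of legs gives a diagram, provided at most $D$ legs remain.*

*(b) Let $k\le q\le D$, with $q$ even if $k$ is even. Then some diagram with at most $D$ vertices has $q$ legs.*

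*(c) Every diagram extends to a $k$-leg diagram by adding at most $D$ vertices.*

*Proof.* For (a), a set that meets both diagrams has $\partial\ge k+k-2(k/2)=k$.

For (b), start with one vertex and repeatedly attach a vertex along $\lceil k/2\rceil-1$ legs. Each step adds one leg if $k$ is odd and two legs if $k$ is even.

For (c), suppose there are more than $k$ legs. By submodularity, two intersecting tight sets have a tight union. Hence the maximal tight sets partition the vertices, and none of them holds all the legs. Attach a new vertex $y$ to $j=\lfloor k/2\rfloor+1$ legs that do not all lie in one maximal tight set.

If a nonempty set $X$ holds $j'$ of these legs, then $\partial(X\cup\{y\})=\partial X+k-2j'$. This is at least $k$ when $j'\le k/2$. When $j'=j$, the set $X$ is not tight. Then $\partial X\ge2j$, using parity if $k$ is even, and the same bound holds. We obtain a diagram with fewer legs, and we iterate. ∎

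**Proof that $0<c^\star<\infty$.** Let $v!f_v$ count all diagrams on $[v]$ with labelled slots. Condition 2 gives $f_v\le L\sum_{0<i<v}f_if_{v-i}$ for $v\ge2$. So $f_v\le L^v$, and $c^\star>0$.

By Lemma 5, $a_v>0$ for infinitely many $v$. A $k$-leg diagram is connected, by condition 1, so it has no nontrivial automorphism preserving the labels of slots and legs. Thus $a_v\ge v!$ whenever $a_v>0$, and $c^\star\le1$. ∎

### A.4 Decomposing derivable sets

A nonempty graph $U$ is a *region* if there is a system $W$ with the following properties:

- $|{\oplus}X|\ge k$ for every nonempty $X\subset W$;
- $U$ is carried by a subset of a derivable set of $W$;
- every edge of $U$ is a variable of degree exactly two in $W$.

In a region, $\partial X\ge|{\oplus}X|\ge k$ for all nonempty $X$. A graph is *admissible* if it is a disjoint union of regions. Induced subgraphs of admissible graphs are admissible.

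A *fragment* is a graph obtained from a $k$-leg diagram by deleting at most $2D$ vertices. By Lemma 5(c), every diagram is a fragment.

**Proposition 6.** *The vertices of a region $U$ with $B$ legs can be partitioned into at most $LB$ sets, each inducing a fragment.*

*Proof.* Let $W$ be as in the definition. For $T\subset W$, we have $\delta(T\cap U)\le|{\oplus}T|$. Restricting a derivation to $U$ and applying Lemma 4 and Theorem 3, we get a linked carving of $U$ of width at most $D$.

**Step 1: reduction to a path.** Mark the leaves that have legs. The subtree spanned by the marked leaves consists of at most $2B$ paths whose inner nodes have degree two in that subtree. A further subtree hangs from each such inner node, and we call its set of leaves a *block*. If only one leaf is marked, the other leaves form a single block.

A block contains no leg of $U$, so $\partial=\delta$ on its subsets. Hence every block is a diagram. Each marked vertex is also a diagram. It remains to partition the union of the blocks along one path into at most $L$ fragments.

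The path gives nested sets $P_0\subset P_1\subset\cdots$ whose successive differences are blocks. Put $w_l=\delta(P_l)\le D$. For an interval $I=[i,j]$, let $R(I)=P_j\setminus P_i$. Let $\mathrm{pass}(I)$ be the number of edges from $P_i$ to $U\setminus P_j$, and set
$$\Phi(I)=\max_I w-\min_I w-\mathrm{pass}(I)\in[-D,D].$$
Passing to a subinterval does not increase $\Phi$. We prove by induction on $\Phi(I)$ that $R(I)$ splits into a bounded number of fragments. The induction has at most $2D+1$ levels, so the final bound depends only on $D$.

Call an index *low* if it attains $\min_Iw$. A subinterval with no low index has smaller $\Phi$. So the induction hypothesis, together with at most two single blocks, handles the part between two consecutive low indices. It also handles the parts before the first low index and after the last one. We may therefore assume that $i<j$ and that both are low.

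Put $q=w_i-\mathrm{pass}(I)$. The graph $R(I)$ has $q$ left legs, coming from edges to $P_i$, and $q$ right legs, coming from edges to $U\setminus P_j$.

**Step 2: the case $q\ge k$.** Set $q'=q$, unless $k$ is even and $q$ is odd, in which case set $q'=q+1$. In the latter case all the numbers $w_l-\mathrm{pass}(I)$ are odd, since blocks have even boundary. They are then at most $D-1$.

Take a diagram $H$ with $q'$ legs from Lemma 5(b), and glue $q$ of its legs to the left legs of $R(I)$. Adding the blocks to $H$ one at a time gives sets with boundary $w_l-\mathrm{pass}(I)+q'-q\le D$. This verifies condition 2.

By linkedness and Menger's theorem, $R(I)$ contains $q$ edge-disjoint paths from its left legs to its right legs. Hence every set $X$ that meets $H$ has $\partial X\ge\partial(X\cap H)\ge k$. Nonempty subsets of $R(I)$ also have $\partial\ge k$. The glued graph is therefore a diagram, and $R(I)$ is a fragment by Lemma 5(c).

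**Step 3: segments in the case $q<k$.** Put $m_0=i$. Let $m_a$ be the first low index $l>m_{a-1}$ with $\mathrm{pass}([m_{a-1},l])=\mathrm{pass}(I)$, and stop when there is none. This defines segments $S_a=R([m_{a-1},m_a])$ for $1\le a\le M$.

The remaining interval $[m_M,j]$ is a single point or has smaller $\Phi$. The same holds for $[m_{a-1},l']$, where $l'$ is the last low index before $m_a$. The part between $l'$ and $m_a$ was handled in Step 1. So the remainder and each individual segment split into boundedly many fragments.

By construction, consecutive segments are joined by exactly $q$ edges, and no edge joins nonconsecutive segments. Each segment has boundary $2q<2k$. It is connected, since every component has boundary at least $k$.

If $M\le2D+2$, we are done. Otherwise it suffices to show that
$$R'=S_{D+2}\cup\dots\cup S_{M-D-1}$$
is a fragment.

**Step 4: projecting the derivation.** Form a graph $G$ from $R'$ and two new vertices $y,y'$. Join $y$ to the $q$ left legs, join $y'$ to the $q$ right legs, and add $k-q$ edges between $y$ and $y'$. Fix $z\in S_{D+1}$ and $z'\in S_{M-D}$. For $T\subset W$, let $\pi(T)$ consist of $T\cap R'$, together with $y$ if $z\in T$, and with $y'$ if $z'\in T$. We claim that
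$$\delta_G(\pi(T))\le D\qquad\text{whenever }|{\oplus}T|\le D.\tag{1}$$

Such a set $T$ cuts at most $D$ edges of $U$. Since segments are connected, the indicator of $T$ is constant on some $S_\alpha$ with $\alpha\le D+1$, and on some $S_\beta$ with $\beta\ge M-D$.

Take the graph induced on $S_\alpha\cup\dots\cup S_\beta$ and discard its legs. Contract $S_\alpha$ and $S_\beta$ to single vertices and join these by $k-q$ new edges. Call the result $J$. It is $k$-edge-connected. Indeed, a cut separating the two contracted vertices has at least $q+(k-q)$ edges, by linkedness. Any other cut is the boundary of a nonempty subset of $U$.

We first show that $\delta_J(T)\le D$. Let $e$ be the number of original edges of $J$ cut by $T$. If $T$ takes the same value on $S_\alpha$ and $S_\beta$, then $\delta_J(T)=e\le D$.

Otherwise, change $T$ on $S_{\alpha+1},\dots,S_{\beta-1}$ so that it takes there its value on $S_\alpha$. The resulting set $T'$ is nonempty. Every variable of these segments is an edge of $J$ and has degree two in $W$. Hence
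$$k\le|{\oplus}T'|=|{\oplus}T|-e+q,$$
and so $\delta_J(T)=e+k-q\le D$.

Next, let $P$ be the image of $S_\alpha\cup\dots\cup S_{D+1}$ in $J$. It satisfies $\delta_J(P)=k$. If a vertex set $X$ of $J$ contains the image of $z$, then
$$\delta_J(X\cup P)\le\delta_J(X)+k-\delta_J(X\cap P)\le\delta_J(X).$$
If it does not, we apply this inequality to the complement of $X$. So giving all of $P$ the value of $z$ never increases a cut. The same holds on the right, with $z'$. Contracting these two sets turns $J$ into $G$ and $T$ into $\pi(T)$. This proves (1), and also shows that $G$ is $k$-edge-connected.

The map $\pi$ preserves symmetric differences and does not increase cardinality. It sends a derivable set containing $U$ to the whole vertex set of $G$. By Lemma 4, $G$ has a carving of width at most $D$. Rooting it at $y'$ shows that $G-y'$ is a $k$-leg diagram. Hence $R'$ is a fragment. ∎

### A.5 Proof of Theorem 1(a)

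Let $c<c^\star$, and fix $\gamma>1/c^\star$ with $c\gamma<1$.

**First moment bounds.** The number of fragments on $[v]$ is at most $\sum_{j\le2D}a_{v+j}\le Lv!\gamma^v$, and each has at most $L$ legs. By Proposition 6, an admissible graph with at most $B$ legs is specified by a partition into at most $LB$ fragments and a partial pairing of their legs. So there are at most
$$v!\,\gamma^v(2v)^{LB}$$
such graphs on $[v]$ with labelled slots.

A graph with $B'\le B$ legs has $(kv+B')/2$ edges and legs in total. A system carrying it is obtained by assigning a variable to each of these. Every system of size $v$ has $v!\,k!^v$ labellings, and lies in $\mathcal I$ with probability $p^v$. Therefore the expected number of $W\subset\mathcal I$ of size $v$ that carry an admissible graph with at most $B$ legs is at most
$$(c\gamma)^v(2v)^{LB}\,n^{B/2}.\tag{2}$$

Suppose we also require $b(W)=\beta$. Then only $(kv+\beta)/2$ distinct variables are used, and the $(B'-\beta)/2$ coincidences can be specified in at most $(kv)^{B'-\beta}$ ways. The bound becomes
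$$(c\gamma)^v(2v)^{L(B+|\beta|)}\,n^{\beta/2}.\tag{3}$$

**Pruning.** Put $B_0=D+6D^2$, and let $B_1\ge B_0$ be sufficiently large in terms of $D$. Call a nonempty system $W$ *tame* if $|W|\le\log^3n$ and $W$ carries an admissible graph with at most $B_1(1+|b(W)|)$ legs.

Delete from $\mathcal I$ every constraint that lies in a tame subset with $b\le k-1$, and call the result $\mathcal I'$. Summing (3) over $v\le\log^3n$ and $\beta\le k-1$ shows that, with high probability, at most $n^{(k-1)/2}(\log n)^{O(1)}$ constraints are deleted. By construction,
$$b(W)\ge k\qquad\text{for every tame }W\subset\mathcal I'.\tag{4}$$
By (2), with high probability every subset of $\mathcal I$ that carries an admissible graph with at most $B_0$ legs has size at most $\log^2n$. We work on these events, with $n$ large.

**Lemma 7.** *Every nonempty set $T$ derivable in $\mathcal I'$ carries an admissible graph with at most $B_0$ legs. Consequently $T$ is tame, and $|{\oplus}T|\ge k$.*

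*Proof.* We use induction along a derivation, together with a closure argument of the type used in [1, 12]. The claim is clear for a single constraint. Let $T$ be the symmetric difference of two earlier terms.

*Unions of earlier terms are tame.* Let $W=T^1\cup\dots\cup T^r$ be a nonempty union of $r\le2D$ earlier terms. Then $|W|\le\log^3n$ and $\mathrm{one}(W)\le2D^2$. On each piece $T^h\setminus(T^1\cup\dots\cup T^{h-1})$, take the subgraph induced by the graph of $T^h$. Together these form an admissible graph carried by $W$.

List the occurrences of each variable in the order of the pieces. A newly created leg is an occurrence of a variable that already occurs in an earlier piece. Third and later occurrences number $\mathrm{ex}(W)$ in total. A second occurrence belongs to a variable of degree one in $T^1\cup\dots\cup T^{h-1}$, which leaves at most $2D^2$ possibilities for each $h$. So the number of legs is at most
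$$2DB_0+4D^3+\mathrm{ex}(W).\tag{5}$$
Since $\mathrm{ex}(W)\le2D^2+|b(W)|$, the system $W$ is tame.

*Closure.* Start with $W$ equal to the union of the two terms that produce $T$, so that $b(W)\le2D$. Whenever an earlier term $T'$ satisfies $|{\oplus}(T'\cap W)|>|{\oplus}T'|$, replace $W$ by $W\cup T'$.

Each replacement lowers $b$. To see this, put $Y=T'\setminus W$. Let $o$ be the number of occurrences in $Y$ of variables of $V(W)$. Let $\nu$ be the number of variables outside $V(W)$ that have degree one in $Y$. Then
$$|{\oplus}(T'\cap W)|\le|{\oplus}T'|-\nu+o,\qquad b(W\cup Y)-b(W)\le\nu-o.$$
The first inequality forces $o>\nu$, and the second shows that $b$ drops.

By (4), the process stops before $W$ is a union of $2D$ terms. At that point $b(W)\ge k$, so $\mathrm{ex}(W)\le2D^2$. Moreover, intersecting all the terms with $W$ gives a derivation of $T$ inside $W$.

*No small boundaries.* Suppose that a nonempty $X\subset W$ has $|{\oplus}X|<k$. Restrict the graph of $W$ to $X$. Each edge that is cut has a variable that is odd in $X$ or has degree at least three in $W$. So at most $k+3\,\mathrm{ex}(W)$ legs are added to (5). Thus $X$ is tame and $b(X)<k$, contradicting (4).

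*The graph of $T$.* Take as edges the variables of degree two in $W$ whose two occurrences both lie in $T$. By the preceding two paragraphs, this graph is a region. It has at most $|{\oplus}T|+3\,\mathrm{ex}(W)\le B_0$ legs. ∎

**The pseudo-expectation.** We follow [11, 18]. Set $\tilde{\mathbb E}x_{\oplus T}=\sigma_T$ for every set $T$ derivable in $\mathcal I'$, and set all other moments to zero. This is well defined. Indeed, if $\oplus T=\oplus T'$, then $T\triangle T'$ is derivable with no odd variable, so it is empty by Lemma 7.

On sets of size at most $D/2$, declare $X\sim Y$ if $X\triangle Y=\oplus T$ for a derivable $T$. This is an equivalence relation, and the signs multiply along it. The moment matrix is therefore block diagonal, with each block of the form $\xi\xi^\top$ for a sign vector $\xi$. Hence it is positive semidefinite.

Every constraint of $\mathcal I'$ is satisfied, so $\mathrm{SoS}_D(\mathcal I)\ge|\mathcal I'|/m$. This proves part (a). ∎

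### A.6 Proof of Theorem 1(b)

Let $c>c^\star$, and put $s=\lceil k/2\rceil\le D/2$ and $u=\lfloor k/2\rfloor$. Fix $\eta>0$ such that $c'=c(1-2\eta)^{k/2}>c^\star$. Partition $[n]$ into sets $V_1,V_2$ of size $\lfloor\eta n\rfloor$ and three sets $V_3,V_4,V_5$ of nearly equal size.

Since $c'>c^\star$, we can choose a fixed $v$ for which
$$K=a_v\,c'^{\,v}/v!$$
is as large as we wish. The constants $L$ do not depend on $v$, and dependence on $v$ is shown by $O_v$.

We use two elementary facts. First, the expected number of subsets of $\mathcal I$ with size at most $2v+2$ and $b\le\beta$ is $O_v(n^{\beta/2})$. Second,
$$b(T\cup T')=b(T)+b(T')-b(T\cap T')-2\,\big|(V(T)\cap V(T'))\setminus V(T\cap T')\big|.\tag{6}$$

**Step 1: many derived constraints.** A *copy* is a set $T$ of $v$ constraints on $V_3\cup V_4\cup V_5$ with the following properties:

- all its variables have degree at most two;
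- the variables of degree two form the edges of a $k$-leg diagram;
- $\oplus T=U\cup P\cup\{j\}$, where $U\subset V_3$ has size $u$, $P\subset V_4$ has size $s-1$, and $j\in V_5$.

Counting labellings as in A.5, the expected number $\mu$ of copies satisfies
$$L^{-1}Kn^{k/2}\le\mu\le LKn^{k/2}.$$
A nonempty subset $X$ of a copy has $b(X)=\partial X\ge k$. By (6), the expected number of pairs of copies sharing a constraint is $O_v(n^{k/2})$. So the number of copies is $(1+o(1))\mu$ with high probability.

Two distinct copies *conflict* if they have the same $U$, and also the same $P$ or the same $j$. They then share more than $k/2$ legs. We claim that their union has $b<k$.

If the copies have no common constraint, this follows from (6). Otherwise put $X=T\cap T'$. By (6), $b(T\cup T')\ge k$ would force $X$ to be tight and to hold $h>k/2$ legs of $T$. But then $\partial(T\setminus X)=2(k-h)<k$, which is impossible. This proves the claim. Hence, with high probability, only $o(\mu)$ copies are in a conflict. Discard them.

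Let $Y$ be the number of copies with a given $P$. By symmetry and the bound on intersecting pairs,
$$\mathbb EY\to\infty,\qquad\mathbb EY^2\le(\mathbb EY)^2+O_v(\mathbb EY).$$
Discard all copies whose $P$ has $Y>100\,\mathbb EY$, and do the same for $j$. This removes at most $(1/50+o(1))\mu$ copies in expectation. With probability at least $0.9$, the remaining family $\mathcal A$ has size at least $\mu/2$.

For Steps 2 and 3, we condition on the signed constraints inside $V_3\cup V_4\cup V_5$, and assume that $|\mathcal A|\ge\mu/2$.

**Step 2: an auxiliary signed graph.** Call a constraint *fresh* if it has the form $C=U\cup\{i\}\cup Q$, where $U\subset V_3$ has size $u$, $i\in V_1$, and $Q\subset V_2$ has size $s-1$. Fresh constraints are independent of the conditioning.

For every fresh $C$ and every $T\in\mathcal A$ with the same $U$, draw an edge
$$\{i\}\cup P\ \longleftrightarrow\ Q\cup\{j\}$$
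with sign $\sigma_C\sigma_T$. We call $T\cup\{C\}$ the *support* of this edge. The result is an ordinary bipartite multigraph $\Lambda$ on $N\le2n^s$ vertices, with edge set $E$.

Each $U$ occurs in at most $n$ members of $\mathcal A$. Hence $\mathrm{Var}|E|\le n\,\mathbb E|E|$, while $\mathbb E|E|\ge L^{-1}Kn^s$. Since $s\ge2$, we get $|E|\ge L^{-1}Kn^s$ with high probability.

Call $i$ the *base* of the vertex $\{i\}\cup P$, and $Q$ the base of $Q\cup\{j\}$. With $d=LK$, the following hold.

- A given fresh constraint produces at most one edge at a given vertex, because $\mathcal A$ has no conflicts.
- The expected number of edges from a given vertex to vertices with a prescribed base is at most $d/n$. The expected degree of a vertex is at most $d$.

For the second property, each $P$ lies in at most $LKn^{k/2-s+1}$ members of $\mathcal A$, and each $j$ in at most $LKn^{k/2-1}$. After multiplication by $p$, this gives $LKn^{1-s}$ for each base $Q$, and $LK/n$ for each base $i$.

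**Step 3: a spectral bound.** We use the non-backtracking method of [4, 8], which was applied to XOR in [7]. Index a matrix $\mathsf B$ by the directed edges of $\Lambda$. Put $\mathsf B_{ef}=\sigma_e$ if $f$ starts at the end of $e$ and is not its reversal, and $\mathsf B_{ef}=0$ otherwise. Let $t+1=\lfloor(\log n)/10\rfloor$.

Expand $\|\mathsf B^t\|_F^2$ as a sum over pairs of non-backtracking walks of $t+1$ edges with the same first edge and the same last edge. After averaging over the fresh signs, a pair contributes only if it uses every fresh constraint an even number of times.

Project such a pair to the multigraph $H$ whose vertices are the bases visited and whose edges are the fresh constraints used. Then $H$ is connected and has at most $t+1$ edges. By the first property in Step 2, the projected walks are non-backtracking. So $H$ has at most two vertices of degree one.

Let $g$ be the cycle rank of $H$. Since $\sum(\deg-2)=2g-2$, all degrees are at most $2g+2$. A spanning tree has at most $2g+2$ leaves. Thus $H$ is obtained from the starting vertex by attaching at most $2g+2$ paths and then $g$ edges. Up to isomorphism, the number of projected pairs with this value of $g$ is at most
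$$(t+2)^{6g+4}(2g+2)^{2t+2}\le(t+2)^{6g+4}\,4^{t+1}n^{g/5}.$$

Fix one isomorphism type. A pair of walks of this type is determined by its starting vertex and by the constraint chosen at each step that uses a new constraint. Exactly $g$ of those steps lead to a base already visited. By the second property in Step 2, the expected number of pairs of this type is at most $2n^sd^{t+1}n^{-g}$.

Summing over $g$ gives
$$\mathbb E\|\mathsf B^t\|_F^2\le n^{s+o(1)}(4d)^{t+1}.$$
By Markov's inequality, the spectral radius satisfies $\rho(\mathsf B)\le L\sqrt K$ with high probability.

Let $\mathsf M$ be the signed adjacency matrix of $\Lambda$, and $\Delta$ its diagonal matrix of degrees. Suppose that $0<\theta<1$ and that $\varphi\ne0$ lies in the kernel of
$$\mathrm{Id}-\theta\mathsf M+\theta^2(\Delta-\mathrm{Id}).$$
For a directed edge $e$ from $X$ to $Y$, put $\psi(e)=\sigma_e\varphi(Y)-\theta\varphi(X)$. Direct substitution gives $\mathsf B\psi=\psi/\theta$, and $\psi\neq0$ because $\theta^2\ne1$.

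So the displayed matrix is nonsingular for $0\le\theta<\min(1,1/\rho(\mathsf B))$. By continuity it is positive definite on that range, and hence $\mathsf M\preceq\theta^{-1}\mathrm{Id}+\theta\Delta$. Take $\theta=1/(L\sqrt K)$ with $L$ large. For any unit vectors $w_X$,
$$\frac1{|E|}\sum_{e=XY\in E}\sigma_e\langle w_X,w_Y\rangle\le\frac{N}{2\theta|E|}+\theta\le\frac L{\sqrt K}\le\frac12,\tag{7}$$
once $K$ is large enough. We now fix $v$ so that this holds.

**Step 4: returning to the original constraints.** Given a pseudo-expectation, choose unit vectors $w_X$, for $|X|\le D/2$, with $\langle w_X,w_Y\rangle=\tilde{\mathbb E}x_{X\triangle Y}$. For $S\subset\mathcal I$ with $|{\oplus}S|\le D$, define
$$\mathrm{err}(S)=\big(2-2\sigma_S\,\tilde{\mathbb E}x_{\oplus S}\big)^{1/2}.$$
This equals $\|w_X-\sigma_Sw_Y\|$ whenever $X\triangle Y=\oplus S$.

If $A$, $A'$ and $A\triangle A'$ all have size at most $D$, there are sets $X,Y,Z$ of size at most $D/2$ with $X\triangle Y=A$ and $Y\triangle Z=A'$. To find them, start from $A\setminus A'$, $A\cap A'$ and $A'\setminus A$. At most one of these has size $D/2+h$ with $h>0$. In that case, take the symmetric difference of all three with an $h$-element subset of it.

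The triangle inequality now shows that $\mathrm{err}$ is subadditive at each step of a derivation. By Lemma 5(a), the support $S_e$ of an edge of $\Lambda$ forms a diagram with $2s$ legs. Therefore
$$\mathrm{err}(S_e)\le\sum_{C\in S_e}\mathrm{err}(\{C\}).$$

Let $\omega(C)$ be the number of supports that contain $C$. By (6), two supports sharing a constraint have a union with $b\le4s-k$. So, without conditioning,
$$\mathbb E\sum_C\omega(C)^2=O_v(n^{2s-k/2}).$$
By Markov's inequality, a bound of this order holds with probability at least $0.9$.

By (7), the average of $\mathrm{err}(S_e)^2$ over the edges is at least $1$. Since $\mathrm{err}\le2$, we obtain
$$\frac{|E|}2\le\sum_{e}\mathrm{err}(S_e)\le\Big(\sum_C\omega(C)^2\Big)^{1/2}\Big(\sum_C\mathrm{err}(\{C\})^2\Big)^{1/2}.$$
This holds for all pseudo-expectations simultaneously. Put
$$F=m\big(1-\mathrm{SoS}_D(\mathcal I)\big)=\tfrac14\min_{\tilde{\mathbb E}}\sum_C\mathrm{err}(\{C\})^2 .$$
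We have shown that $F\ge\varepsilon_0n^{k/2}$ with probability at least $1/2$, for a constant $\varepsilon_0>0$.

Resampling the presence and sign of one $k$-set changes $F$ by at most one. It leaves $F$ unchanged unless that set is present before or after. The Efron–Stein inequality gives $\mathrm{Var}\,F\le p\binom nk=O(n^{k/2})$. Hence $F\ge\varepsilon_0n^{k/2}/2$ with high probability, which proves part (b). ∎

### A.7 Proof of Theorem 2

Let $D=k=2r$, so that every diagram has exactly $k$ legs. The decomposition below is a case of the classical structure of minimum cuts [6]. For $k=4$ it resembles the parquet equations of many-body theory [5].

A tight subset $Z$ of a diagram induces a diagram. Indeed, submodularity gives $\partial(X\cap Z)\le\partial X$, so the recursive splitting can be intersected with $Z$.

A *split* is a partition of a diagram into two tight sets. Each side holds $r$ legs, and $r$ edges join the two sides. The induced partition of the labelled legs is the *channel* of the split. There are $\kappa$ possible channels. By condition 2, every diagram with at least two vertices has a split.

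Two splits cannot have all four intersections of their sides nonempty. The boundaries of those intersections would sum to at least $4k$, whereas their sum is at most $k+2(r+r)=3k$. Two different channels would force all four intersections to be nonempty. Hence all splits of a diagram have the same channel, and they are nested.

These splits cut the diagram into a chain of at least two pieces. Each piece has boundary at most $2r$, so it is tight, with $r$ legs on the left and $r$ on the right. It is a diagram with no split in its own left–right channel, since such a split would give a further split of the whole diagram. Conversely, any chain of such pieces is a diagram by Lemma 5(a), and its splits are exactly the junctions of the chain.

Fix a channel. Let $r!\,\phi(z)$ be the exponential generating function of the diagrams that split in this channel. Let $r!\,J(z)$ be that of all other diagrams. Put $\lambda=k!\,z/r!$, which accounts for the single vertex. The edges at each junction of a chain can be labelled in $r!$ ways, so
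$$\phi=\frac{J^2}{1-J},\qquad\frac{\Gamma}{r!}=\lambda+\kappa\phi,\qquad J=\lambda+(\kappa-1)\phi .$$

Eliminating $\phi$ gives $\kappa J^2-(1+\lambda)J+\lambda=0$, and therefore
$$J=\frac{1+\lambda-\sqrt{(1+\lambda)^2-4\kappa\lambda}}{2\kappa}.$$
The singularity nearest the origin is at
$$\lambda=2\kappa-1-2\sqrt{\kappa(\kappa-1)}=\left(\sqrt\kappa-\sqrt{\kappa-1}\right)^2.$$
Since $\Gamma/r!=J+(J-\lambda)/(\kappa-1)$, the series $\Gamma$ has the same radius of convergence as $J$. Substituting $z=r!\,\lambda/k!$ completes the proof. ∎
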